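\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Assump}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[The conformal Calabi flow on three-manifolds]
{Long-time existence and infinite-time bubbling of the conformal Calabi flow on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E99; 53C18; 35B44}

\begin{abstract}
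We study the gradient flow of the squared $L^2$ norm of the scalar curvature in a conformal class on a closed three-manifold. The flow exists for all time, and it converges if the initial energy does not exceed an explicit threshold. We show that convergence fails in general. Every closed three-manifold carries a conformal class with an open set of initial metrics, of energies arbitrarily close to the threshold, from which a round sphere splits off at infinite time. Examples include the conformal class of any closed hyperbolic manifold containing an embedded unit ball. The proof combines Moser iteration with a Pohozaev identity which compares the masses of two Green's functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Calabi proposed to find canonical metrics by minimizing the $L^2$ norm of the scalar curvature $R$. On a closed surface the Calabi flow $\partial_tg=(\Delta R)g$ preserves the conformal class, and Chru\'sciel \cite{Chr} proved that it exists for all time and converges for every initial metric. In dimension three, the same idea leads to the \emph{conformal Calabi flow}
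\begin{equation}\label{flow}
\partial_tg=\phi\,g,\qquad \phi:=4\Delta_gR+\frac12\Bigl(R^2-\frac EV\Bigr),
\end{equation}
where $V$ is the volume of $g$ and $E:=\int_MR^2\,dV$. This is the negative gradient flow of $E$ among conformal metrics of fixed volume. Its stationary points are called \emph{extremal metrics}. They include all metrics of constant scalar curvature.

Chang and Wu \cite{CW} studied this flow as a way of producing extremal metrics. They obtained global existence, and convergence along a sequence of times, on certain closed three-manifolds. Chang \cite{Chang} considered the four-dimensional analogue. To our knowledge it has remained open whether \eqref{flow} exists for all time and converges for arbitrary initial data.

The second order counterpart of \eqref{flow}, the Yamabe flow, suggests an affirmative answer. It always converges in dimension three by Brendle \cite{Brendle}, and the case of negative Yamabe constant, due to Ye \cite{Ye}, is the simplest one. On the other hand, non-convergence is known for the CR Yamabe flow \cite{APH}. For fourth order flows which change the conformal class we refer to Streets \cite{Streets} and Bour \cite{Bour}, and for a Hermitian analogue of \eqref{flow} to Chen, Ma and Sheng \cite{CMS}.

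We answer the question of existence affirmatively and the question of convergence negatively. The counterexamples have negative Yamabe constant. Let $Y$ be the Yamabe constant of the conformal class, let $Y_-:=\max\{-Y,0\}$, and let $Y_S=6(2\pi^2)^{2/3}$ be the Yamabe constant of the round sphere. Put
\[
\cE_*:=\bigl(Y_-^{3/2}+Y_S^{3/2}\bigr)^{4/3}.
\]

\begin{Thm}\label{main}
Let $M$ be a closed connected three-manifold.
\begin{enumerate}
\item For every smooth initial metric, the flow \eqref{flow} exists for all time.
\item If $EV^{1/3}\le\cE_*$ initially, it converges smoothly to an extremal metric.
\item Some conformal class on $M$ contains, for every $\eps>0$, a non-empty relatively open set of initial metrics with $EV^{1/3}<\cE_*+\eps$ whose flows do not converge, even along a sequence of times $t_j\to\infty$ and modulo diffeomorphisms.
\item If $M$ has a hyperbolic metric containing an embedded closed ball of radius one, then the conformal class of that metric is as in \textup{(3)}.
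\end{enumerate}
\end{Thm}

In particular the threshold in (2) is sharp on every $M$. By residual finiteness, (4) applies to a finite cover of any closed hyperbolic three-manifold. We now fix notation and state the criterion behind (3) and (4).

\subsection{The flow of the conformal factor}
Fix a smooth metric $g_0$ with volume form $d\mu$, Laplacian $\Delta_0$ and scalar curvature $R_0$. For a positive function $u\in W^{2,2}(M)\subset C^0(M)$ and $g=u^4g_0$ we have
\[
Lu=Ru^5,\qquad L:=-8\Delta_0+R_0,\qquad dV=u^6d\mu .
\]
Balls, distances and unlabelled norms refer to $g_0$. We write $\norm{\cdot}_g$ for the norm of $L^2(M,dV)$, and set
\[
\sigma:=\sqrt{E/V},\qquad D:=\norm{\phi}_g^2,\qquad A:=\int_Mu^8\,d\mu .
\]
The quantity $A$, an analogue of the Bondi mass used in \cite{Chr}, will measure concentration. Under a variation $\dot g=fg$,
\begin{equation}\label{var}
\dot R=-2\Delta_gf-Rf,\qquad (dV)^{\cdot}=\tfrac32f\,dV,\qquad
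\dot E=-\int_M\phi f\,dV\quad\text{if }\dot V=0 .
\end{equation}
Thus $V$ is constant along the flow and $E'=-D$. The equation for $u$ is quasilinear and strictly parabolic with leading part $\partial_t+8u^{-8}\Delta_0^2$, so it has a unique smooth solution for a short time. Scaling the metric only rescales time.

\subsection{Two masses and a criterion for bubbling}

\begin{Assump}\label{A1}
The Yamabe constant is negative, and $g_0$ is the metric in the conformal class with $R_0=-6$.
\end{Assump}

Let $G_x>0$ solve $(-\Delta_0+\frac32)G_x=4\pi\delta_x$, and let $r$ be the distance from $x$. Near $x$ we have $(-\Delta_0+\frac32)(G_x-1/r)=O(1/r)$. Elliptic estimates therefore give a continuous function $H$ on $M$, the \emph{mass}, such that
\begin{equation}\label{green}
G_x=\frac1r+H(x)+O(r^{1/2}),\qquad \nabla\Bigl(G_x-\frac1r\Bigr)=O(r^{-1/2}).
\end{equation}
The operator here is $-\Delta-R/4$, which is not the conformal Laplacian. On the unit sphere $-\Delta-R/4=-\Delta-\frac32$ has the Green's function $\sin\kappa(\pi-\theta)/(\sin\kappa\pi\,\sin\theta)$, where $\theta$ is the distance from the pole. Its mass is
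\[
H_S:=-\kappa\cot\kappa\pi=0.41\ldots,\qquad \kappa:=\sqrt{5/2}.
\]

\begin{Assump}\label{A2}
There is a point $x_0\in M$ with $H(x_0)<H_S$.
\end{Assump}

Under Assumption \ref{A1} we normalize the volume to be $V_*:=\mu(M)+2\pi^2$. Since $Y=-6\mu(M)^{2/3}$, the threshold $\cE_*$ then corresponds to the energy $E_*:=36V_*$. We also put
\[
U(y):=\bigl(1+\tfrac14|y|^2\bigr)^{-1/2},\qquad
U_{x,\lambda}:=\lambda^{1/2}\bigl(\lambda^2+\tfrac14r^2\bigr)^{-1/2}.
\]
The metric $U^4|dy|^2$ on $\R^3$ is that of the unit sphere, and $-8\Delta U=6U^5$. If $\theta$ is the spherical distance from $y=0$, then $U=\cos(\theta/2)$.

\begin{Thm}\label{bubble}
Suppose that Assumptions \ref{A1} and \ref{A2} hold, and let $\eps>0$. Among the smooth positive functions with $V=V_*$ there is a non-empty $W^{2,2}$-open set of initial data, with $E_*<E<E_*+\eps$, for which the flow satisfies
\[
u(t)-1-U_{x(t),\lambda(t)}\longrightarrow0\quad\text{in }H^1(M)\text{ as }t\to\infty .
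\]
Here $\lambda(t)\to0$, and $x(t)$ converges to a point of $M$. No sequence $g(t_j)$ with $t_j\to\infty$ converges in $C^0$ to a Riemannian metric, even modulo diffeomorphisms.
\end{Thm}

\subsection{The plan of the proof}
Section \ref{exist} proves long-time existence and convergence below the threshold. The rest of the paper concerns a unit sphere attached to $(M,g_0)$ by a thin neck.

Formally, the neck changes the energy to first order by an amount proportional to the sum of the scalar curvatures on its two sides. Here that sum is $6-6=0$. The next term is $1536\pi\lambda(H_S-H(x))$, so under Assumption \ref{A2} the neck prefers to close. We do not use this expansion. Instead we describe metrics near the threshold in Sections \ref{conc} and \ref{point}, and isolate the coefficient $H_S-H$ by a Pohozaev identity in Section \ref{poho}. Section \ref{trap} deduces an energy barrier and a gradient inequality, which together trap the flow. The examples are constructed in Section \ref{ex}.

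\section{Bounds on the solution and long-time existence}\label{exist}

In this section the Yamabe constant may have any sign. Constants depend on $g_0$ and on a number $\Lambda\ge1$ with
\begin{equation}\label{Lam}
E\le\Lambda,\qquad \Lambda^{-1}\le V\le\Lambda .
\end{equation}
We use the Harnack and weak Harnack inequalities for $-\Delta_0+W$ with $W$ bounded in $L^p$, $p>3/2$; see \cite{Tr}.

\begin{Lem}\label{small}
There are $\eps_0,\tau_0>0$ such that, if $\tau\le\tau_0$ and $\int_{B_{2\tau}(x)}dV\le\eps_0$, then
\[
\sup_{B_\tau(x)}u\le C\inf_{B_\tau(x)}u\le C\tau^{-1/2}\Bigl(\int_{B_\tau(x)}dV\Bigr)^{1/6}.
\]
\end{Lem}

\begin{proof}
Replacing $(g_0,u)$ by $(\tau^{-2}g_0,\tau^{1/2}u)$ leaves $g$ unchanged, so let $\tau=1$. We have $Lu=Wu$ with $W=Ru^4$, and $\norm{W}_{L^{3/2}(B_2)}\le\Lambda^{1/2}\eps_0^{1/6}$. Test the equation with $\chi^2u^3$, where $\chi$ is a cutoff function. For small $\eps_0$ the Sobolev inequality absorbs the term containing $W$, and bounds $u$ in $L^{12}(B_{3/2})$. Then $W=(Ru^3)u$ is bounded in $L^{12/7}(B_{3/2})$, and the Harnack inequality applies.
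\end{proof}

If the hypothesis holds at every $x$ for one fixed $\tau$, then a chain of balls and \eqref{Lam} bound $u$ from above and away from zero. In particular, an upper bound on $u$ implies a lower bound.

\begin{Lem}\label{blow}
Let $u_j$ satisfy \eqref{Lam}, with $\lambda_j:=(\max u_j)^{-2}\to0$, and let $x_j$ be maximum points. Along a subsequence, $\lambda_j^{1/2}u_j(\exp_{x_j}\lambda_jy)$ converges locally uniformly on $\R^3$ to a function $\tilde u>0$. The scalar curvatures, in the same coordinates, converge weakly in $L^2_{\mathrm{loc}}$ to a function $\rho$, and $-8\Delta\tilde u=\rho\tilde u^5$. Moreover,
\begin{equation}\label{Rpm}
\int_{\R^3}\rho_+^{3/2}\tilde u^6\,dy\ge Y_S^{3/2},\qquad A(u_j)\to\infty,\qquad \liminf_j\,(EV^{1/3})(u_j)\ge\cE_* .
\end{equation}
\end{Lem}

\begin{proof}
The rescaled functions are at most $1$, equal $1$ at the origin, and solve equations with potentials bounded in $L^2$. Elliptic estimates and the Harnack inequality give the convergence, and $A(u_j)\ge c/\lambda_j$ follows. Since $\tilde u\in L^6$, we may test the limit equation with $\tilde u$ after cutting off at infinity. The sharp Sobolev inequality \cite{Aubin,Talenti} gives
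\begin{equation}\label{chain}
Y_S\norm{\tilde u}_{6}^2\le8\int|\nabla\tilde u|^2=\int\rho\tilde u^6\le\Bigl(\int\rho_+^{3/2}\tilde u^6\Bigr)^{2/3}\norm{\tilde u}_6^2 .
\end{equation}
This is the first inequality in \eqref{Rpm}, and it implies $\liminf\int R_+^{3/2}dV\ge Y_S^{3/2}$. The definition of $Y$ and H\"older's inequality give $\int R_-^{3/2}dV\ge Y_-^{3/2}$ for every metric in the class. Finally $\int|R|^{3/2}dV\le(EV^{1/3})^{3/4}$.
\end{proof}

We pass from a lower bound on $u$ to a Sobolev inequality for $g$, and from there by Moser iteration to a bound on $R$. The same steps are taken for the Yamabe flow by Lye and Vertman \cite[Sections 3 and 4]{LV}, building on \cite{ACM,Brendle}.

\begin{Lem}\label{moser}
Let $u\ge\Lambda^{-1}$ be smooth. For every $\eta>0$ and every smooth $f$,
\begin{equation}\label{sup}
\norm f_\infty\le\eta\norm{\Delta_gf}_g+C_\eta\norm f_g .
\end{equation}
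Furthermore $\norm R_\infty\le C(1+\sqrt D)$.
\end{Lem}

\begin{proof}
The Sobolev inequality of $g_0$ applied to $uf$, and conformal covariance of $L$, give
\[
\norm f_{L^6(dV)}^2\le C\int_M\bigl(8|\nabla f|_g^2+Rf^2\bigr)dV+C\int_Mu^{-4}f^2dV .
\]
Since $\int Rf^2dV\le\sqrt E\,\norm f_g^{1/2}\norm f_{L^6(dV)}^{3/2}$, we obtain $\norm f^2_{L^6(dV)}\le C(\norm{\nabla f}_g^2+\norm f_g^2)$. Moser iteration for the heat equation now gives $\norm{e^{t\Delta_g}f}_\infty\le Ct^{-3/4}\norm f_g$ for $t\le1$; see also \cite[Section 2.4]{Davies}. Writing $f=e^{t\Delta_g}f-\int_0^te^{t'\Delta_g}\Delta_gf\,dt'$ with $t$ small proves \eqref{sup}. For the last claim apply \eqref{sup} to $R$, and note that $\norm{\Delta_gR}_g\le C(\sqrt D+\norm R_\infty+1)$ by the definition of $\phi$.
\end{proof}

\begin{Prop}\label{reg}
If a solution of \eqref{flow} satisfies $\Lambda^{-1}\le u\le\Lambda$ on $[0,T)$, where $T\le\infty$, then $u(t)$ is bounded in every $C^k(M)$ on $[0,T)$.
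\end{Prop}

\begin{proof}
For $\partial_tg=\phi g$ we have $\partial_t\Delta_gR=\Delta_g\partial_tR-\phi\Delta_gR+\frac12\langle\nabla\phi,\nabla R\rangle$. Using \eqref{var}, $\int\phi\,dV=0$ and integration by parts, we find
\[
D'=-\int_M\Bigl(16(\Delta_g\phi)^2+12R\phi\,\Delta_g\phi+\tfrac34R^2\phi^2+\tfrac54\sigma^2\phi^2+\phi^3\Bigr)dV .
\]
Hence $D'\le-8\norm{\Delta_g\phi}_g^2+C\norm\phi_\infty^2+D^2$, and \eqref{sup} gives $D'\le CD(1+D)$. As $\int_0^TD\,dt\le E(0)$, the function $D$ is bounded.

By Lemma \ref{moser}, $R$ is bounded. Elliptic estimates then bound $u$ in $C^{1,1/2}$, next $R$ in $W^{2,2}\subset C^{1/2}$, and next $u$ in $C^{2,1/2}$. Since $\partial_tu$ is bounded in $L^2$, interpolation shows that $u,\nabla u,\nabla^2u$ are uniformly H\"older continuous in space and time. The flow has the form
\[
\partial_tu+8u^{-8}\Delta_0^2u=b(x,u,\nabla u)\cdot\nabla^3u+c(x,u,\nabla u,\nabla^2u)-\tfrac18\sigma^2u
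\]
with smooth $b$ and $c$, and $\sigma^2$ is Lipschitz in $t$. Linear parabolic Schauder estimates, applied repeatedly, prove the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
Since $\partial_tu^3=\frac34\phi u^3$,
\[
\norm{u(t)^3-u(t')^3}_{2}\le\tfrac34\sqrt{E(0)\,|t-t'|}.
\]
If the maximal time $T$ is finite, the densities $u(t)^6$ are therefore uniformly integrable; the same observation is made in \cite{CMS}. Lemma \ref{small} applies with a fixed radius, and Proposition \ref{reg} allows us to continue the flow. This proves (1).

In (2), either the flow is stationary or $EV^{1/3}<\cE_*$ for $t>0$. In the second case $u$ is bounded for all time by Lemma \ref{blow}. It is then bounded away from zero, and in every $C^k$. As $D$ is integrable, some sequence $u(t_j)$ converges smoothly to an extremal $u_\infty$.

The functional $EV^{1/3}$ is real analytic on positive functions in $W^{4,2}$. Its Hessian is an elliptic operator of order four, up to a term of finite rank. So the \L ojasiewicz--Simon inequality \cite{Simon,Chill} holds: for some $\gamma\in(0,\frac12]$ we have $|E(u)-E(u_\infty)|^{1-\gamma}\le C\sqrt D$ for all $u$ of the given volume in a $W^{4,2}$-neighbourhood of $u_\infty$. While the flow stays in this neighbourhood, $\sqrt D\le-C\frac d{dt}(E-E(u_\infty))^\gamma$. Thus its $L^2$ length after time $t_j$ tends to zero with $j$. By interpolation with the $C^k$ bounds, it never leaves the neighbourhood and converges smoothly.
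\end{proof}

\section{Concentration at the threshold energy}\label{conc}

Sections \ref{conc} to \ref{poho} use only Assumption \ref{A1} and the normalization $V=V_*$. To each $u$ we associate a maximum point $x$ and the scale $\lambda=u(x)^{-2}$. We write $r$ for the distance from $x$, and
\[
\ell:=\lambda+r,\qquad U_\lambda:=U_{x,\lambda}.
\]
Note that $U_\lambda$ is comparable to $\sqrt\lambda/\ell$. By \emph{rescaled coordinates} we mean $y\mapsto\exp_x(\lambda y)$.

\begin{Def}
A \emph{threshold sequence} is a sequence $u_j$ with $A\to\infty$ and $\limsup E\le E_*$. An estimate holds \emph{near the threshold} if, for some $\beta$ and $\eps>0$, it holds with a uniform constant whenever $A\ge\beta$ and $E\le E_*+\eps$.
\end{Def}

To prove an estimate near the threshold, it suffices to prove it along a subsequence of every threshold sequence. We omit the index $j$, pass to subsequences freely, and denote the limit of $x$ by $x_*$. The next lemma is a decomposition in the manner of Struwe \cite{Struwe}.

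\begin{Lem}\label{dec}
Along a threshold sequence the following statements hold.
\begin{enumerate}
\item $E\to E_*$ and $\sigma\to6$. In rescaled coordinates, $\sqrt\lambda\,u\to U$ locally uniformly and $R\to6$ in $L^2_{\mathrm{loc}}$.
\item $u-1-U_\lambda\to0$ in $H^1(M)$. On compact subsets of $M\setminus\{x_*\}$ we have $u\to1$ uniformly and $R\to-6$ in $L^2$.
\item For every $\eta>0$ there is $K$ such that, eventually, $ru^2\le\eta$ on $\{K\lambda\le r\le1/K\}$.
\item $u\ge c>0$, $\ell u^2\le C$ and $\lambda A\to\pi^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Since $A\le V_*/\lambda$, we have $\lambda\to0$. The proof of Lemma \ref{blow} and the bound on $E$ force
\[
E\to E_*,\qquad\int R_+^{3/2}dV\to6^{3/2}\cdot2\pi^2,\qquad\int R_-^{3/2}dV\to6^{3/2}\mu(M).
\]
For $t\ge0$ we have $t^2-\frac43\sqrt6\,t^{3/2}+12\ge c(t-6)^2$. Putting $t=|R|$ and integrating gives $\norm{\,|R|-6\,}_g\to0$. So the $g$-volume of $\{R>0\}$ tends to $2\pi^2$.

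Let $p$ be the weak limit of $\one_{\{R>0\}}$ in rescaled coordinates. Then $\rho=6(2p-1)$, and by \eqref{Rpm},
\[
2\pi^2\le\int(2p-1)_+^{3/2}\tilde u^6\le\int p\,\tilde u^6\le2\pi^2 .
\]
Thus equality holds here and in \eqref{chain}. Consequently $\rho$ is a positive constant and $p=1$, while $\tilde u$ is an extremal of the Sobolev inequality. Hence $\tilde u=U$. This proves (1). It also shows that the bubble accounts for all the volume of $\{R>0\}$, that is, $u\one_{\{R>0\}}-U_\lambda\to0$ in $L^6$.

(2) It follows that $Lu=12U_\lambda^5-6u^5+o(1)$ in $H^{-1}$, whereas $LU_\lambda=6U_\lambda^5+o(1)$. Thus $v:=u-U_\lambda$ is bounded in $H^1$ and satisfies $Lv=-6(u^5-U_\lambda^5)+o(1)$. Its weak limit $v_\infty\ge0$ solves $Lv_\infty=-6v_\infty^5$, so it is the constant $0$ or $1$ by the maximum principle. We have $(U_\lambda+v_\infty)^5-U_\lambda^5-v_\infty^5\to0$ in $L^{6/5}$. Testing with $v-v_\infty$ therefore gives
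\[
8\norm{\nabla v}_2^2+6\int_M\bigl(u^5-(U_\lambda+v_\infty)^5\bigr)\bigl(u-(U_\lambda+v_\infty)\bigr)d\mu=o(1).
\]
Both terms are non-negative, so $v\to v_\infty$ in $H^1$. The condition $V=V_*$ yields $v_\infty=1$. Away from $x_*$, Lemma \ref{small} bounds $u$ in $L^\infty$, hence in $W^{2,2}$, and so $u\to1$ uniformly. The claim on $R$ follows from the proof of (1).

(3) By (2), the $g$-volume of $\{K\lambda/2\le r\le2/K\}$ is eventually small if $K$ is large. Apply Lemma \ref{small} on balls of radius $r/4$.

(4) The bound $\ell u^2\le C$ follows from (2), (3) and $u^2\le1/\lambda$. It gives $\lambda u^2\le C/K$ on $\{r\ge K\lambda\}$, so $\lambda A=\int\lambda u^2dV\to\int_{\Sp^3}\cos^2(\theta/2)=\pi^2$.

For the lower bound we use the weak Harnack inequality for a supersolution, as in \cite[Section 3]{LV}. The function $\hat u=\min\{u,1\}$ satisfies $-8\Delta_0\hat u+W\hat u\ge0$ weakly, where $W=|R|u^4\one_{\{u<1\}}$ and $\norm W_2^2\le E$. Hence $\inf\hat u\ge c\norm{\hat u}_1$, and the right side is bounded away from zero by (2).
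\end{proof}

To follow the position of the bubble we define, for $\zeta\in C^\infty(M)$,
\[
X_\zeta:=\frac1A\int_M\zeta u^8\,d\mu,\qquad\text{and we put}\qquad\Psi:=\frac{u^2}A-\frac1{V_*}.
\]
Under a volume preserving variation $\dot g=fg$,
\begin{equation}\label{grads}
(\log A)^{\cdot}=2\int_Mf\Psi\,dV,\qquad \dot X_\zeta=\frac2A\int_Mf\,(\zeta-X_\zeta)u^2\,dV .
\end{equation}
Since $|\zeta-\zeta(x)|u^2\le C_\zeta ru^2\le C_\zeta$ and $u^2\le CA$, near the threshold we have
\begin{equation}\label{Xest}
|\Psi|\le C,\qquad|X_\zeta-\zeta(x)|\le C_\zeta/A,\qquad|\zeta-X_\zeta|\,u^2\le C_\zeta .
\end{equation}

\section{Pointwise bounds on the solution and the scalar curvature}\label{point}

From now on $u$ is smooth unless stated otherwise, and $\delta:=\sqrt D$. We split $u=w+z$ by setting
\[
s:=\frac{R+\sigma}{2\sigma},\qquad w:=su,\qquad z:=(1-s)u .
\]
The function $w$ will describe the sphere and $z$ the rest of the manifold. Conformal covariance and the definition of $\phi$ give
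\[
L(uR)=u^5(R^2-8\Delta_gR)=u^5(2R^2-\sigma^2-2\phi).
\]
With $P:=L+18=-8\Delta_0+12$ we deduce
\begin{align}
Pw&=W_1w-\sigma^{-1}\phi u^5,&W_1&:=(2R-\sigma)u^4+18,\label{weq}\\
Pz&=W_2z+\sigma^{-1}\phi u^5,&W_2&:=(2R+\sigma)u^4+18.\label{zeq}
\end{align}
The kernel of $P^{-1}$ is $G/32\pi$, which is at most $C/\mathrm{dist}$. Direct integration shows that, for $a>3$ and $K\ge0$,
\begin{equation}\label{pot}
P^{-1}\bigl(\ell^{-a}\one_{\{r\ge K\lambda\}}\bigr)\le C_a\,\frac{((1+K)\lambda)^{3-a}}{\ell}.
\end{equation}
The first step below is the barrier argument of the pointwise blow-up theory in \cite{DHR}.

\begin{Prop}\label{pw}
There is $\delta_0>0$ such that, near the threshold and for $\delta\le\delta_0$,
\[
|R|\le C,\qquad u\le C(1+U_\lambda),\qquad|w|\le C(U_\lambda+\delta),\qquad|z|\le C(1+\delta U_\lambda).
\]
\end{Prop}

\begin{proof}
Consider a threshold sequence with $\delta\to0$. Lemmas \ref{moser} and \ref{dec} (4) give $|R|\le C$.

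\emph{The bound on $u$.} By Lemma \ref{dec} (3) we can fix $K$ so large that $-\Delta_0u\le\frac1{20}r^{-2}u$ on $\{K\lambda\le r\le1/K\}$, and that $r^{-1/10}$ and $r^{-9/10}$ are positive supersolutions of $-\Delta_0-\frac1{20}r^{-2}$ there. The maximum principle gives $u\le C(\lambda^{2/5}\ell^{-9/10}+\ell^{-1/10})$ on this annulus, hence on $M$. Therefore
\[
Pu\le Cu^5\le C\bigl(\lambda^2\ell^{-9/2}+\ell^{-1/2}\bigr),
\]
and \eqref{pot} yields $u\le C(1+U_\lambda)$. By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{phipot}
|P^{-1}(\phi u^5)|\le C\delta\Bigl(\int_M\frac{u(q)^4}{\mathrm{dist}(\cdot,q)^2}\,d\mu(q)\Bigr)^{1/2}\le C\delta(1+U_\lambda).
\end{equation}

Let $\mathcal I=\{r\le\sqrt\lambda\}$ and $\mathcal O=M\setminus\mathcal I$. On $\mathcal I$ we have $1+u\le CU_\lambda$. On $\mathcal O$ the functions $u,W_1,W_2,z$ are bounded, and Lemma \ref{dec} (2) gives
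\begin{equation}\label{outer}
W_1\one_{\mathcal O}\to0,\qquad W_2z\one_{\mathcal O}\to12\qquad\text{in }L^4(M).
\end{equation}

\emph{The bound on $w$.} Let $N=\sup|w|/(U_\lambda+\delta)$. On $\mathcal I$ we have $|W_1w|\le CU_\lambda^5$, and $P^{-1}(U_\lambda^5)\le CU_\lambda$ by \eqref{pot}. The product of two inverse distance functions is bounded in $L^{4/3}$. So H\"older's inequality gives
\begin{equation}\label{wout}
|P^{-1}(W_1w\one_{\mathcal O})|\le CN\norm{W_1\one_{\mathcal O}}_4(\sqrt\lambda+\delta).
\end{equation}
Since $U_\lambda\ge c\sqrt\lambda$, equations \eqref{weq}, \eqref{phipot} and \eqref{outer} imply $N\le C+o(1)N$.

\emph{The bound on $z$.} Now let $N=\sup|z|/(1+\delta U_\lambda)$, and suppose that $N\to\infty$. By \eqref{zeq}, \eqref{phipot} and \eqref{pot},
\begin{align*}
|z|&\le C(1+\delta U_\lambda)+CP^{-1}(U_\lambda^4|z|)\\
&\le C\Bigl(1+\frac NK\Bigr)(1+\delta U_\lambda)+\frac{C\lambda}{\ell}\sup_{r\le K\lambda}|z| .
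\end{align*}
Put $n:=1+\delta\lambda^{-1/2}$, so that $n\lambda/\ell\le C(1+\delta U_\lambda)$. For a large fixed $K$ we obtain $\sup_{r\le K\lambda}|z|\ge cNn$, whereas $|z|\le Nn$ everywhere.

In rescaled coordinates, $z/(Nn)$ has Laplacian bounded in $L^2_{\mathrm{loc}}$. It therefore converges locally uniformly to a bounded function $\hat z\not\equiv0$. We have $\lambda^2W_2\to18U^4$ in $L^2_{\mathrm{loc}}$, with $|\lambda^2W_2|\le CU^4$ on $\mathcal I$. Passing to the limit in \eqref{zeq} gives
\begin{equation}\label{hom}
\hat z=\frac{18}{32\pi}\,|y|^{-1}*(U^4\hat z).
\end{equation}
Hence $|\hat z|\le CU$, and $\hat z/U$ is a bounded solution of $-\Delta f=\frac32f$ on the punctured unit sphere. The puncture is removable, and the eigenvalues of $\Sp^3$ are $0,3,8,\dots$. So \eqref{hom} has no non-zero bounded solution, which is a contradiction.
\end{proof}

\begin{Lem}\label{lim}
Along a threshold sequence with $\delta=o(\sqrt\lambda)$, we have $w/\sqrt\lambda\to2G_{x_*}$ locally uniformly on $M\setminus\{x_*\}$. In rescaled coordinates, $z$ converges locally uniformly to
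\[
Z:=Uf,\qquad f:=\frac{2\sin\kappa\theta}{\sin\kappa\pi\,\sin\theta}.
\]
\end{Lem}

\begin{proof}
Away from $x_*$, the terms \eqref{phipot} and \eqref{wout} are $o(\sqrt\lambda)$. By dominated convergence, the measures $\lambda^{-1/2}W_1w\one_{\mathcal I}\,d\mu$ converge to a point mass at $x_*$ of weight $6\int U^5dy=64\pi$. This proves the first claim.

In \eqref{zeq}, the term \eqref{phipot} tends to zero uniformly, and $P^{-1}(W_2z\one_{\mathcal O})\to P^{-1}12=1$ uniformly by \eqref{outer}. So any limit $Z$ of $z$ is a bounded solution of
\[
Z=1+\frac{18}{32\pi}|y|^{-1}*(U^4Z).
\]
Such a solution is unique, since \eqref{hom} has only the trivial one. The function $Uf=\sin\kappa\theta/(\sin\kappa\pi\sin(\theta/2))$ is smooth and tends to $1$ at infinity. It solves $-8\Delta Z=18U^4Z$ because $-\Delta_{\Sp^3}f=\frac32f$. Thus $Z=Uf$.
\end{proof}

\section{A Pohozaev identity}\label{poho}

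The mass of a Green's function governs three-dimensional blow-up for the Yamabe equation and its perturbations; see Schoen \cite{Schoen} and Druet \cite{Druet}. For our system two masses appear, one from the boundary term for $w$ and one from its coupling to $z$. Set
\[
\Theta:=1536\pi^3(H_S-H)\in C^0(M).
\]

\begin{Prop}\label{key}
Consider a threshold sequence for which $\norm{\phi-m\Psi}_g=o(1/A)$, with real numbers $m=m_j$. Then $Am\to2\Theta(x_*)$.
\end{Prop}

\begin{proof}
\emph{Step 1: $m\to0$.} Fix $0\le\chi\in C_c^\infty(M\setminus\{x_*\})$ with $\chi\not\equiv0$. By Lemma \ref{dec} (2), $\Delta_g\chi$ is bounded in $L^2$ and
\[
\int\phi\chi\,dV=\int\Bigl(4(R+6)\Delta_g\chi+\tfrac12(R^2-\sigma^2)\chi\Bigr)dV\to0 .
\]
On the other hand $\int\Psi\chi\,dV\to-V_*^{-1}\int\chi\,d\mu\ne0$. Hence $m\to0$, and
\begin{equation}\label{dm}
\delta\le C|m|+o(\lambda)\to0 .
\end{equation}
In particular Proposition \ref{pw} applies.

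\emph{Step 2: derivatives of $w$.} Let $h:=U_\lambda+\delta$. Let $\Omega$ be the ball $\{r\le\lambda\}$ or a dyadic annulus outside it, so that $\ell$ and $h$ are constant on $\Omega$ up to a bounded factor. From \eqref{weq} we have $|\Delta_0w|\le C\ell^{-2}h+C|\phi|u^5$. Also $\norm{\phi u^5}_{L^2(\Omega)}\le\delta\sup_\Omega u^2\le C\ell^{-1/2}h$, because $u\le C\ell^{-1/2}$ and $\delta u\le Ch$. Interior estimates give
\begin{equation}\label{der}
\ell\norm{\nabla w}_{L^2(\Omega)}+\ell^2\norm{\nabla^2w}_{L^2(\Omega)}\le C\ell^{3/2}h .
\end{equation}
Thus $w^\sharp:=r\partial_rw+\frac12w$ is bounded by $Ch$ in quadratic mean on each $\Omega$. In rescaled coordinates $\sqrt\lambda\,w\to U$ in $H^1_{\mathrm{loc}}$, so that
\[
\sqrt\lambda\,w^\sharp\to U^\sharp=\tfrac12U\cos\theta\quad\text{in }L^2_{\mathrm{loc}} .
\]

\emph{Step 3: the identity.} Fix a small radius $\tau$ and write $B_\tau=B_\tau(x)$. Since $\nabla(r\partial_r)=g_0+O(r^2)$, integration by parts gives
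\begin{gather*}
-\int_{B_\tau}w^\sharp\Delta_0w\,d\mu=\mathcal B_\tau(w)+O\Bigl(\int_{B_\tau}r^2|\nabla w|^2d\mu\Bigr),\\
\mathcal B_\tau(w):=\int_{\partial B_\tau}\Bigl(\frac\tau2|\nabla w|^2-\tau(\partial_rw)^2-\frac12w\,\partial_rw\Bigr).
\end{gather*}
We have $2R-\sigma=\sigma(4s-3)$ and $s^4-4s+3=(1-s)^2(s^2+2s+3)$. So \eqref{weq} can be written as
\[
-8\Delta_0w=6w+\sigma w^5-\sigma z^2(w^2+2wu+3u^2)w-\sigma^{-1}\phi u^5 .
\]
Multiply by $w^\sharp$ and integrate over $B_\tau$. By \eqref{der}, the error term above and the term with $6w$ are at most $C\int_{B_{2\tau}}h^2\le C(\lambda\tau+\delta^2)$. Next,
\[
\int_{B_\tau}w^\sharp w^5=\frac\tau6\int_{\partial B_\tau}w^6+O\Bigl(\int_{B_\tau}r^2w^6\Bigr)=o(\lambda+\delta^2).
\]
We arrive at
\begin{equation}\label{P}
8\mathcal B_\tau(w)+\sigma J+\sigma^{-1}I=O(\lambda\tau+\delta^2)+o(\lambda),
\end{equation}
where the constant in the $O$-term is independent of $\tau$, and
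\[
J:=\int_{B_\tau}w^\sharp z^2(w^2+2wu+3u^2)w\,d\mu,\qquad I:=\int_{B_\tau}\phi\,\frac{w^\sharp}u\,dV .
\]

\emph{Step 4: $\delta=O(\lambda)$.} The integral of $(w^\sharp/u)^2dV$ over $\{K\lambda\le r\le\tau\}$ is at most $CK^{-3}+o(1)$, by \eqref{der} and Proposition \ref{pw}. In rescaled coordinates $w^\sharp/u\to\frac12\cos\theta$ and $\Psi\to(1+\cos\theta)/2\pi^2-1/V_*$. Since $\int_{\Sp^3}\cos\theta=0$ and $\int_{\Sp^3}\cos^2\theta=\pi^2/2$, we get
\begin{equation}\label{I}
I=\bigl(\tfrac18+o(1)\bigr)m+o(\lambda).
\end{equation}
By \eqref{der} and the trace theorem, $|\mathcal B_\tau(w)|\le C_\tau(\lambda+\delta^2)$. Moreover
\[
|J|\le C\int_Mh^2(1+\delta^2U_\lambda^2)(1+U_\lambda^2)\,d\mu\le C(\lambda+\delta^2).
\]
Hence $|m|\le C(\lambda+\delta^2)$, and \eqref{dm} gives $\delta=O(\lambda)$.

\emph{Step 5: the limit.} Lemma \ref{lim} now applies. By \eqref{der} and compactness of the trace, $\mathcal B_\tau(w)/\lambda\to4\mathcal B_\tau(G_{x_*})$. By \eqref{green}, $\mathcal B_\tau(G_{x_*})\to2\pi H(x_*)$ as $\tau\to0$.

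The part of $J$ coming from $\{r\ge K\lambda\}$ is at most $C\lambda(\tau+1/K)$, since $|z|\le C$ and $h\le CU_\lambda$. Therefore $J/\lambda=6\int U^\sharp U^3Z^2dy+O(\tau)+o(1)$. Using $4\kappa^2-1=9$ we compute
\begin{align*}
\int_{\R^3}U^\sharp U^3Z^2dy&=\frac12\int_{\Sp^3}f^2\cos\theta=\frac{8\pi}{\sin^2\kappa\pi}\int_0^\pi\cos\theta\,\sin^2\kappa\theta\,d\theta\\
&=\frac{8\pi}{\sin^2\kappa\pi}\cdot\frac{\kappa\sin2\kappa\pi}{9}=-\frac{16\pi}9H_S .
\end{align*}
Divide \eqref{P} by $\lambda$, pass to the limit along the sequence, and then let $\tau\to0$. With \eqref{I} and $\sigma\to6$ this gives
\[
64\pi H(x_*)-64\pi H_S+\frac1{48}\lim\frac m\lambda=0 .
\]
The claim follows because $\lambda A\to\pi^2$.
\end{proof}

\section{Infinite-time bubbling of the flow}\label{trap}

This section uses Assumptions \ref{A1} and \ref{A2}, with $V=V_*$. Since $\Theta$ is continuous and $\Theta(x_0)>0$, we can fix $\zeta\in C^\infty(M)$ and $a>0$ with
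\[
\zeta<\Theta\ \text{ on }M,\qquad\zeta(x_0)=3a .
\]
We write $X=X_\zeta$. Two applications of Proposition \ref{key} give the inequalities that control the flow.

\begin{Prop}\label{barrier}
There is $\beta_0$ such that $E\ge E_*+X/A$ whenever $A\ge\beta_0$.
\end{Prop}

\begin{proof}
Put $F:=E-X/A$. If the claim fails, there are $\beta_j\to\infty$ such that the infimum of $F$ over
\[
\{u\in W^{2,2}(M):\ u>0,\ V=V_*,\ A\ge\beta_j\}
\]
is less than $E_*$. For fixed $j$, a minimizing sequence is bounded in $L^\infty$, since otherwise \eqref{Rpm} would give $\liminf F\ge E_*$ along a subsequence. So it is bounded away from zero and in $W^{2,2}$. As $E=\int u^{-4}(Lu)^2d\mu$ is weakly lower semicontinuous on such sets, the infimum is attained by some $u=u_j$.

For large $j$ this function is not constant, so the differentials of $V$ and $A$ are independent, and the multiplier rule applies. It has the form $L(uR)=2R^2u^5+b(\cdot,u)$ in the sense of distributions, with $b$ smooth. The right side is in $L^1$, so $uR\in L^q$ for all $q<3$. The right side is then in $L^p$ for all $p<3/2$, so $uR$ is in every $L^q$. Bootstrapping with $Lu=Ru^5$ shows that $u$ is smooth.

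Let $\nu\ge0$ be the multiplier of the constraint $\log A\ge\log\beta_j$. By \eqref{var} and \eqref{grads} the Euler--Lagrange equation reads
\[
\phi=\Bigl(\frac{2X}A-2\nu\Bigr)\Psi-\frac2{A^2}(\zeta-X)u^2 .
\]
The $u_j$ form a threshold sequence, and the last term is $O(A^{-2})$ by \eqref{Xest}. Proposition \ref{key} gives
\[
2\Theta(x_*)=\lim\,(2X-2A\nu)\le2\zeta(x_*),
\]
contrary to the choice of $\zeta$.
\end{proof}

\begin{Prop}\label{gradient}
Near the threshold, $X\ge a$ implies $\sqrt D\ge c/A$ with $c>0$.
\end{Prop}

\begin{proof}
Otherwise there is a threshold sequence with $X\ge a$ and $\norm\phi_g=o(1/A)$. Proposition \ref{key} with $m=0$ gives $\Theta(x_*)=0$. But $\Theta(x_*)>\zeta(x_*)=\lim X\ge a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bubble}]
Fix $\beta\ge\beta_0$ and $\eps_1>0$ such that all estimates established near the threshold hold when $A\ge\beta$ and $E\le E_*+\eps_1$. If in addition $X\ge a$, then \eqref{grads}, \eqref{Xest} and Proposition \ref{gradient} show that along the flow
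\begin{equation}\label{speed}
|X'|+|(1/A)'|\le C\sqrt D/A\le C_1D,\qquad A^{-2}\le CD .
\end{equation}
We may assume $\eps<\min\{\eps_1,a/\beta,a/C_1\}$. Consider the open set
\[
\mathcal U:=\{A>\beta,\ X>2a,\ E<E_*+\eps\}.
\]
On $\mathcal U$ we have $E>E_*$ by Proposition \ref{barrier}.

\emph{The set $\mathcal U$ is not empty.} Let $u=1+\chi U_{x_0,\lambda}$, where $\chi$ is a cutoff function equal to one near $x_0$. Then $Lu=-6+6U_{x_0,\lambda}^5+O(U_{x_0,\lambda})$, and so
\[
u^{-2}Lu=-6+6U_{x_0,\lambda}^3+o(1)\quad\text{in }L^2(M)
\]
as $\lambda\to0$. Thus $E\to E_*$, $V\to V_*$, $A\to\infty$ and $X\to\zeta(x_0)=3a$. After normalizing the volume, $u\in\mathcal U$ for small $\lambda$.

\emph{The flow is trapped.} Start the flow in $\mathcal U$. As long as $A\ge\beta$ and $X\ge a$, Proposition \ref{barrier} gives
\[
E_*+a/A\le E<E_*+\eps .
\]
Hence $A>a/\eps>\beta$ and $\int_0^tD\,dt'<\eps$. By \eqref{speed}, $X>2a-C_1\eps>a$. So both inequalities persist for all time. Again by \eqref{speed}, $1/A$ has a limit and is square integrable on $[0,\infty)$. Therefore $A\to\infty$ and $\lambda\to0$.

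\emph{The energy tends to $E_*$.} Let $\sigma_\infty=\lim\sigma\ge6$, and choose times $t_j\to\infty$ with $D(t_j)\to0$. Proposition \ref{pw} applies at these times. Its bound on $w$, together with $u\ge c$, shows that $R\to-\sigma_\infty$ locally uniformly away from $x_*$. There $u$ converges to a bounded positive solution of $Lu_\infty=-\sigma_\infty u_\infty^5$. The singularity at $x_*$ is removable, so $u_\infty^4=6/\sigma_\infty$.

The bound on $z$ shows that $R\to\sigma_\infty$ locally uniformly in rescaled coordinates. So the limit in Lemma \ref{blow} solves $-8\Delta\tilde u=\sigma_\infty\tilde u^5$. By the classification of positive solutions on $\R^3$ \cite{CGS}, it defines a round sphere of volume $(6/\sigma_\infty)^{3/2}\,2\pi^2$. The bound $u\le C(1+U_\lambda)$ shows that no volume is lost between the two regions. Thus $V_*=(6/\sigma_\infty)^{3/2}V_*$, and $\sigma_\infty=6$.

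\emph{Conclusion.} Every sequence $u(t_j)$ with $t_j\to\infty$ is now a threshold sequence, and Lemma \ref{dec} (2) gives the asserted asymptotics. For each $f\in C^\infty(M)$ we have $|X_f'|\le C_fD$ as in \eqref{speed}, so $X_f$ converges. By \eqref{Xest}, $f(x(t))$ converges as well, and hence $x(t)$ does.

Finally, by Lemma \ref{dec} (3) the $g(t)$-area of the sphere $\{r=\sqrt\lambda\}$ tends to zero. This sphere divides $M$ into two parts whose volumes tend to $2\pi^2$ and $\mu(M)$. So the Cheeger constant of $g(t)$ tends to zero, which excludes $C^0$ convergence modulo diffeomorphisms along any sequence.
\end{proof}

\section{Conformal classes with negative mass}\label{ex}

It remains to verify Assumption \ref{A2} in examples. As $H_S>0$, it is enough to find a point of negative mass.

\begin{Lem}\label{hyp}
Let $\hat g$ be a metric on $M$ with scalar curvature $-18\le\hat R\le-6$. Suppose that it contains an embedded closed hyperbolic ball $B$ of radius one with centre $x_0$. Then its conformal class has $Y<0$ and $H(x_0)<0$.
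\end{Lem}

\begin{proof}
Clearly $Y<0$. Write $g_0=v^4\hat g$. Evaluating $-8\hat\Delta v+\hat Rv=-6v^5$ at a minimum of $v$ gives $v\ge1$. Let $\Gamma:=v(x_0)\,v\,G_{x_0}$. By conformal covariance, away from $x_0$,
\[
8\hat\Delta\Gamma=(\hat R+18v^4)\Gamma .
\]
Thus $\hat\Delta\Gamma\ge0$ outside $B$, and $\hat\Delta\Gamma\ge\frac32\Gamma$ in $B\setminus\{x_0\}$. Let $\varrho$ be the $\hat g$-distance from $x_0$. The $g_0$-distance is $r=v(x_0)v\varrho+O(\varrho^3)$, so $\Gamma=1/\varrho+v(x_0)^2H(x_0)+o(1)$.

Let $\bar\Gamma(\varrho)$ be the spherical mean of $\Gamma$, and put $y=\bar\Gamma\sinh\varrho$. Then
\[
y''\ge\kappa^2y>0\ \text{ on }(0,1],\qquad y(0)=1,\qquad y'(0)=v(x_0)^2H(x_0).
\]
The divergence theorem on $M\setminus B$ gives $\bar\Gamma'(1)\le0$, that is, $y'(1)/y(1)\le\coth1<1.32$. The quotient $q=y'/y$ satisfies $q'\ge\kappa^2-q^2$. If $H(x_0)\ge0$, then $q(0)\ge0$, and comparison gives $q(1)\ge\kappa\tanh\kappa>1.45$. This is a contradiction.
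\end{proof}

We also need the following theorem of Lohkamp \cite[Theorem 1]{Lohkamp}. Let $g$ be a metric on a manifold of dimension at least three and $\Omega$ an open set. Let $f$ be a smooth function with $f<R_g$ on $\Omega$ and $f=R_g$ elsewhere. Then for every $\eta>0$ there is a metric which equals $g$ outside the $\eta$-neighbourhood of $\Omega$ and has scalar curvature between $f-\eta$ and $f$.

\begin{proof}[Proof of Theorem \ref{main} (3) and (4)]
Part (4) follows from Lemma \ref{hyp} and Theorem \ref{bubble}, since the flow commutes with scaling.

For (3), let $\chi\ge0$ be a non-increasing cutoff function on $[0,\infty)$, equal to one on $[0,\sinh2]$. The metric
\[
\frac{d\xi^2}{1+\xi^2\chi(\xi)}+\xi^2g_{\Sp^2}
\]
on $\R^3$ contains a hyperbolic ball of radius two and is Euclidean outside a compact set. Its scalar curvature is $-6\chi-2\xi\chi'\ge-6$.

Take a metric on $M$ which is flat on some ball. Scale it up until its scalar curvature exceeds $-6$ and the flat ball is large enough to receive the metric above. After this insertion $R\ge-6$ on $M$. Apply Lohkamp's theorem with $f=-6$, $\Omega=\{R>-6\}$ and $\eta=\frac12$. The resulting metric is unchanged on the hyperbolic unit ball and satisfies the hypotheses of Lemma \ref{hyp}. Theorem \ref{bubble} completes the proof.
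\end{proof}

\section{Further directions and open problems}

We have not decided what happens above the threshold when $Y\ge0$. At higher energies the possible bubbles are the extremal metrics in the conformal class of the round sphere, and we do not know whether all of them are round.

For $Y<0$ and $H>H_S$ everywhere, the sign in Proposition \ref{key} is reversed. We expect that flows starting slightly above the threshold then converge, which would make Assumption \ref{A2} sharp up to the case of equality. Finally, the formal expansion of the energy suggests that $\lambda(t)$ is comparable to $1/t$ in Theorem \ref{bubble}. Neither statement is proved here.

\end{document}
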